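# Measure rigidity for random non-invertible maps in dimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stationary measures of random iterations of finitely many non-invertible maps of an interval or a circle, in the chaotic regime. For real polynomials that do not all have the same Julia set, every ergodic stationary measure of positive entropy is absolutely continuous, and there are only finitely many such measures. For typical analytic interval maps, a positive Lyapunov exponent suffices. A generic pair of smooth expanding circle maps has exactly one stationary measure.

## 1. Introduction

Let $M$ be a compact interval or the circle $\mathbb R/\mathbb Z$. Let $f_1,\dots,f_k:M\to M$, $k\ge2$, be $C^\infty$ maps with finitely many critical points. Fix probabilities $p_i>0$ and consider the chain $x_{n+1}=f_{\omega_n}(x_n)$, where the $\omega_n$ are independent with law $p$. For a word $w=w_1\cdots w_n$ put $f_w=f_{w_n}\circ\dots\circ f_{w_1}$.

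A probability measure $\nu$ is *stationary* if $\nu=\sum p_i(f_i)_*\nu$. For an ergodic stationary $\nu$, let $\mathbb P$ be the law of the stationary orbit $z=(\omega_n,x_n)_{n\in\mathbb Z}$. The shift $T$ is ergodic for $\mathbb P$. The (fibre) entropy and the Lyapunov exponent of $\nu$ are
$$h=h_{\mathbb P}(T)-H(p),\qquad \lambda=\sum_i p_i\int\log|f_i'|\,d\nu ,$$
where $H$ is Shannon entropy. They satisfy Ruelle's inequality $h\le\max(\lambda,0)$ [BB].

The basic problem is to describe and count the ergodic stationary measures.

### Previous results

*The contracting regime.* Malicet [M] treated homeomorphisms. Brofferio, Oppelmayer and Szarek [BOS] extended his method to non-invertible maps that are injective on average: $\sum p_i\,\#f_i^{-1}(x)\le1$ for all $x$. Under this condition and a boundary condition, Hille, Horbacz, Oppelmayer and Szarek [HHOS] proved uniqueness, proximality and a central limit theorem; see also [HOS].

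Injectivity on average forces $h=0$ (see §2.1), and without it new phenomena appear. There is a piecewise affine example with several stationary measures in [BOS]. Goverse and Kleptsyn [GK] found smooth systems with an atomic stationary measure and no common invariant measure.

*The chaotic regime.* A single chaotic map has uncountably many ergodic measures of positive entropy. For several maps, rigidity is known when there is arithmetic structure. Rudolph [Ru] and Johnson [J] proved it for $\times a,\times b$ in positive entropy, and Hochman and Shmerkin [HS] gave extensions based on independence of the expansion rates. Dayan, Ganguly and Weiss [DGW] proved that affine expanding maps $d_ix+\alpha_i$ satisfying an irrationality condition have a unique stationary measure.

There is also a rigidity theory for random *diffeomorphisms* in dimension at least two [BRH, BEFRH, BZ]. It relies on randomness of the stable directions. In the invertible extension of a one-dimensional system, the stable direction is not random.

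We know of no earlier classification for random logistic maps with finitely many parameter values. Nor do we know an earlier uniqueness theorem for finitely many expanding circle maps that are not simultaneously conjugate to affine maps.

### Results

**Theorem A (polynomials).** *Let $f_1,\dots,f_k$ be nonconstant real polynomials mapping an interval $M$ into itself. Suppose that no infinite compact set $K\subset\mathbb C$ satisfies $f_i^{-1}(K)=K$ for all $i$. Then every ergodic stationary measure with $h>0$ is absolutely continuous. The number of such measures is at most the number of points of $M$ that are critical for some $f_i$.*

When all degrees are at least two, the hypothesis says that the Julia sets are not all equal. It cannot be dropped, as iterates of a single polynomial show. No hyperbolicity, genericity or Diophantine condition is assumed.

The Julia set of $ax(1-x)$ has logarithmic capacity $1/a$, so we obtain:

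**Corollary.** *A random logistic map $x\mapsto ax(1-x)$, where $a$ takes finitely many values in $(0,4]$ and is not constant, has at most one ergodic stationary measure of positive entropy. Such a measure is absolutely continuous.*

We say that there are *no critical relations* if the points $f_w(f_i(c))$ are distinct for distinct triples $(i,c,w)$. Here $c$ is a critical point of $f_i$ and $w$ is a possibly empty word.

**Theorem B (analytic interval maps).**

1. *The conclusions of Theorem A hold for real-analytic interval maps with no critical relations.*
2. *Let $f_i:[0,1]\to(0,1)$ be any real-analytic maps, and let $\epsilon>0$ satisfy $f_i+3\epsilon<1$. Put*
$$f_i^{\mathbf t}(x)=f_i(x)+\epsilon\sum_{s\ge0}t_{i,s}\,\frac{x^s}{s!},$$
*where the $t_{i,s}$ are independent and uniform in $[0,1]$. For almost every $\mathbf t$, every ergodic stationary measure of $(f_i^{\mathbf t})$ with $\lambda>0$ is absolutely continuous. There are only finitely many such measures.*

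Let $\mathcal E$ be the space of $k$-tuples of $C^\infty$ circle maps with $|f_i'|>1$, with the $C^\infty$ topology.

**Theorem C (expanding maps).**

1. *There is an open dense set $\mathcal O\subset\mathcal E$ on which there is at most one ergodic stationary measure with $h>0$. Such a measure is equivalent to Lebesgue measure.*
2. *For every tuple in $\mathcal E$, the set of $t$ for which $(f_1+t,f_2,\dots,f_k)$ has an ergodic stationary measure with $h=0$ has Hausdorff dimension zero.*
3. *A residual set of tuples in $\mathcal E$ has a unique stationary measure. It is absolutely continuous, and the random orbit of **every** point almost surely equidistributes towards it.*

Part 3 is a generic, nonlinear counterpart of Furstenberg's $\times2,\times3$ conjecture, with no entropy hypothesis.

We do not settle the zero-entropy case for individual systems, such as a given pair of logistic maps. Theorems A and B also do not assert that a measure with $\lambda>0$ exists.

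### The main dichotomy

Let $D_n=D_n(z)$, $n\in\mathbb Z$, be the derivative cocycle: $D_0=1$ and $D_{n+1}=f_{\omega_n}'(x_n)D_n$. If $h>0$, almost every orbit has a *Poincaré function*
$$\pi_z(t)=\lim_{n\to\infty}f_{\omega_{-1}}\circ\dots\circ f_{\omega_{-n}}(x_{-n}+D_{-n}t),\qquad \pi_z:\mathbb R\to M. \tag{1}$$
Write $j\pi_z$ for its Taylor series at $0$. The constant term is $x_0$.

**Theorem D.** *Let $\nu$ be an ergodic stationary measure with $h>0$. Then at least one of the following holds.*

*(i) $\nu$ is absolutely continuous. Moreover, if $\nu(E)=1$, then for almost every $z$ the set $E$ contains Lebesgue-almost every point of $\pi_z(\mathbb R)$.*

*(ii) For every $n\ge1$,*
$$H(\omega_{-n},\dots,\omega_{-1},x_{-n}\mid j\pi_z)\ \ge\ nH(p).$$

Thus a singular measure can exist only if the Poincaré function forgets as much of the past as the noise contains.

The proof compares $\pi_z$ with the leafwise measure $\eta_z$ on the unstable leaf. In §3 we show that the future and $\eta_z$ leave at least $H(p)$ of uncertainty in each step of the past. In §4 we show that, unless (i) holds, they determine $j\pi_z$. Sections 5, 6 and 8 rule out (ii) in the settings above, and §7 treats zero entropy.

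Section 3 is in the spirit of the invariance principle [L, AV] and of Hochman's use of sceneries [Ho]. Section 4 adapts Ratner's shearing argument [Ra] and the drift method of [BQ, EM, BRH]. Section 7 is a transversality argument in the tradition of [PS]. The separation of jets in §8 is related to the dual iterated function systems of [BKT].

## 2. Poincaré functions and leafwise measures

In §§2–6, $\nu$ is ergodic and $h>0$. By Ruelle's inequality $\lambda>0$, so $\log|D_1|$ is integrable.

### 2.1 Symbols

For each $i$ choose a finite partition $\mathcal P_i$ of $M$ into points and open intervals, with $f_i$ a diffeomorphism on each open interval. If $M$ is an interval, cut exactly at $\partial M$ and at the critical points of $f_i$. On the circle, add cuts so that the intervals and their images have length less than $1/2$.

Let $Q_n\in\mathcal P_{\omega_n}$ contain $x_n$. Put $a_n=(\omega_n,Q_n)$ and $a_{[i,j)}=(a_i,\dots,a_{j-1})$. The cylinder
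$$C_n=\{y: f_{\omega_0\cdots\omega_{j-1}}(y)\in Q_j\text{ for }0\le j<n\}$$
is an interval on which all these maps are injective.

The process $(a_n)$ has entropy $H(p)+h$. Indeed, finitely many extra cut points split each cylinder of length $n$ into $O(n)$ pieces, so they do not change the entropy, and such refinements generate.

Let $\kappa_z$ be the conditional law of $x_0$ given $(a_n)_{n<0}$. We fix a version that is a Borel function of these symbols. Conditioning also on $(\omega_n)_{n\ge0}$ does not change it.

**Lemma 1.** *Almost surely $\kappa_z$ has no atoms and $\bigcap_nC_n=\{x_0\}$.*

*Proof.* The conditional probability of $a_{[0,n)}$ given the past symbols is $p_{\omega_0}\cdots p_{\omega_{n-1}}\kappa_z(C_n)$. By the chain rule for information and Birkhoff's theorem,
$$-\tfrac1n\log\kappa_z(C_n)\to h>0 .$$
So the interval $\bigcap C_n\ni x_0$ is $\kappa_z$-null. Since $x_0$ has conditional law $\kappa_z$, this measure has no atoms. For an atomless measure, the union of all nondegenerate null intervals is null. Hence $\bigcap C_n$ is almost surely a point. ∎

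In particular, $\nu$ has no atoms, all $Q_n$ are almost surely open, and modulo null sets
$$\mathcal F:=\sigma(a_0,a_1,\dots)=\sigma(x_0,\omega_0,\omega_1,\dots).$$
Gibbs' inequality now gives
$$H(p)+h=H(a_{-1}\mid\mathcal F)\le H(p)+\mathbb E\log\sum_ip_i\,\#f_i^{-1}(x_0).$$
This explains why $h>0$ is incompatible with injectivity on average.

### 2.2 Poincaré functions

If $M$ is an interval, extend the $f_i$ to $\mathbb R$ with all derivatives bounded. If they are analytic, keep them analytic near $M$. On the circle, use lifts.

Let $Z_0$ be the invariant conull set of orbits with $f'_{\omega_n}(x_n)\ne0$ for all $n$ and $\frac1n\log|D_n|\to\lambda$ as $n\to\pm\infty$. For $z\in Z_0$ and $j\ge1$ put
$$g_j(t)=\frac{f_{\omega_{-j}}(x_{-j}+D_{-j}t)-f_{\omega_{-j}}(x_{-j})}{D_{-j+1}}. \tag{2}$$
Then $g_j(0)=0$ and $g_j'(0)=1$. For $s\ge2$,
$$\sup|g_j^{(s)}|\le C_s|D_{-j}|^s/|D_{-j+1}|=O(e^{-\lambda j/2}).$$
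So $g_j-\mathrm{id}$ is summable in every $C^s$ norm on compact sets. Therefore $G_n=\lim_Ng_{n+1}\circ\dots\circ g_N$ exists in $C^\infty_{\rm loc}$, and $G_n\to\mathrm{id}$.

It follows that the limit (1) exists. The functions $P_n(t)=P_n^z(t):=\pi_{T^nz}(D_nt)$ satisfy
$$P_0=\pi_z,\qquad P_{n+1}=f_{\omega_n}\circ P_n\quad(n\in\mathbb Z),\qquad P_{-n}=x_{-n}+D_{-n}G_n\quad(n\ge0). \tag{3}$$

We show below that almost surely all $P_n$ take values in $M$. For analytic maps, the estimates on $g_j$ hold on complex discs whose radii tend to infinity. So the $P_n$ are then real-analytic, and $j\pi_z$ determines $\pi_z$. For polynomials the $P_n$ are entire.

Put $z^t=(\omega_n,P_n(t))_{n\in\mathbb Z}$. If $z,z^t\in Z_0$, then $\pi_z'(t)\ne0$ and
$$P_n^{z^t}\big(\pi_z'(t)u\big)=P_n^z(t+u). \tag{4}$$
It is enough to check this for $n=0$. By (3), $P_{-N}(t)+P_{-N}'(t)u=P_{-N}(u_N)$ with $u_N\to t+u$. Now apply (1) to $z^t$.

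### 2.3 Leafwise measures

Let $\mathcal M$ be the space of Radon measures on $\mathbb R$ with $0$ in their support, modulo positive scalars. We normalize by $\int\chi\,d\eta=1$, where $\chi(t)=\max(0,1-|t|)$. With the vague topology, $\mathcal M$ is separable and metrizable.

Write $v\cdot\eta$ and $\eta-t$ for the images of $\eta$ under $u\mapsto vu$ and $u\mapsto u-t$. The action of $v\in\mathbb R^*$ on $\mathcal M$ is continuous.

**Lemma 2.** *There are an invariant conull Borel set $Z_1\subset Z_0$, on which all $P_n$ take values in $M$, and a Borel map $Z_1\ni z\mapsto\eta_z\in\mathcal M$ such that:*

- *(a) $\eta_z$ has no atoms and depends only on $(\omega_n,x_n)_{n<0}$.*
- *(b) $\eta_{Tz}=D_1\cdot\eta_z$.*
- *(c) If $z,z^t\in Z_1$, then $\eta_{z^t}=\pi_z'(t)\cdot(\eta_z-t)$.*
- *(d) If $\mathbb P(N)=0$, then for almost every $z$ we have $z^t\notin N$ for $\eta_z$-almost every $t$.*
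- *(e) If $\eta_z$ is almost surely absolutely continuous, then so is $\nu$.*

*Proof.* For $n\ge0$ let
$$I^n=I_z^n=\{t:P_j(t)\in Q_j\text{ for all }j<-n\}.$$
Let $t\in I^n$. For $j\ll0$, (3) shows that $P_j$ maps the segment $[0,t]$ diffeomorphically onto a short interval. Its endpoints lie in $Q_j$, so it lies in $Q_j$. By induction the same holds for every $j<-n$. Thus $I^n$ is an interval, and $P_{-n}$ is a diffeomorphism on it.

We claim that $I^0$ is almost surely a neighbourhood of $0$. Let $J$ be the set of points of $M$ that have a backward orbit with symbols $(a_j)_{j<0}$. It is a decreasing intersection of images of cylinders, hence an interval. This backward orbit is unique, and each of its terms depends continuously on the point of $J$.

Since $\kappa_z(J)=1$ and $\kappa_z$ has no atoms, almost surely $x_0\in\operatorname{int}J\cap\operatorname{supp}\kappa_z$. Take an open interval $U\ni0$ with $\pi_z(U)\subset J$. By induction on $n$, the $n$-th term of the backward orbit of $\pi_z(t)$ is $P_{-n}(t)$ for all $t\in U$. Indeed, the set where they agree contains $0$, is closed, and is open because $f_{\omega_{-n}}$ is injective on the open set $Q_{-n}$. Hence $U\subset I^0$, proving the claim.

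We have $I_z^n=D_{-n}^{-1}I^0_{T^{-n}z}$. By Poincaré recurrence, $I^n$ increases to $\mathbb R$ almost surely. In particular, all $P_j$ take values in $M$.

Pull back $\kappa_{T^{-n}z}$ by the diffeomorphism $P_{-n}|_{I^n}$. This gives a finite atomless measure on $I^n$ with $0$ in its support. By Bayes' rule, $\kappa_{Tz}$ is almost surely proportional to $(f_{\omega_0})_*(\kappa_z|_{Q_0})$. So these measures are compatible up to scalars, and they define $\eta_z$. Let $Z_1$ be an invariant conull set on which all of the above holds.

Properties (a) and (b) follow from the construction. For (c), take $n$ large enough that $t\in I^n$. Then $z$ and $z^t$ have the same symbols before time $-n$, so $\kappa_{T^{-n}z}=\kappa_{T^{-n}z^t}$. Now use (4).

For (d), condition on $\omega$ and on $(a_j)_{j<-n}$. The orbit is then determined by $x_{-n}$, whose law is $\kappa_{T^{-n}z}$. For $t\in I^n$, the orbit determined by $P_{-n}(t)$ is $z^t$. This proves (d) on each $I^n$.

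Under the hypothesis of (e), $\kappa_z$ is absolutely continuous in a neighbourhood of $\kappa_z$-almost every point. Hence $\kappa_z$ and $\nu=\mathbb E\,\kappa_z$ are absolutely continuous. ∎

**Lemma 3.** *The group $\Gamma_z=\{\tau:\eta_z-\tau\text{ is proportional to }\eta_z\}$ is either almost surely $\{0\}$ or almost surely $\mathbb R$. In the second case, alternative (i) of Theorem D holds.*

*Proof.* The group is closed, and $\Gamma_{T^nz}=D_n\Gamma_z$ with $|D_n|\to\infty$. By Poincaré recurrence, $\inf\{\tau>0:\tau\in\Gamma_z\}$ is almost surely $0$ or $\infty$. By ergodicity it is constant.

If $\Gamma_z=\mathbb R$, then $\eta_z$ is equivalent to Lebesgue measure, so $\nu$ is absolutely continuous by (e). If $\nu(E)=1$, then (d) gives $\pi_z(t)\in E$ for Lebesgue-almost every $t$. Finally, $\pi_z$ maps Lebesgue-null sets to null sets. ∎

## 3. The leafwise measure forgets the noise

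**Proposition 4.** *For all $n\ge1$, $\ H(a_{[-n,0)}\mid\mathcal F,\eta_z)\ge nH(p)$.*

*Proof.* Let $U$ be a real random variable independent of $z$, and put $Y=e^U\cdot\eta_z$. We first show that
$$H(a_{[-n,0)}\mid\mathcal F,Y)=n\,H(a_{-1}\mid\mathcal F,Y). \tag{5}$$
The left side equals $\sum_{j=0}^{n-1}H(a_{-j-1}\mid a_{[-j,\infty)},Y)$. By Lemma 1, the symbols $a_{[-j,\infty)}$ determine $D_{-j}$. So in the $j$-th term we may replace $Y$ by $D_{-j}\cdot Y=e^U\cdot\eta_{T^{-j}z}$. Stationarity gives (5).

Now let $U$ be uniform on $[0,\delta)$. Define $U_n\in[0,\delta)$ by $U_n\equiv U-\log|D_n|\pmod\delta$. Then $(T^nz,U_n)$ has the same law as $(z,U)$. Moreover,
$$Y_n:=e^{U_n}\cdot\eta_{T^nz}=B_n\cdot Y,\qquad\text{where } B_n=e^{U_n-U}D_n\in\pm e^{\delta\mathbb Z}.$$
Since $\mathbb E\big|\log|B_n|\big|=O(n)$, we have $H(B_n)=O_\delta(\log n)$.

The letters $\omega_l,\dots,\omega_{l+n-1}$ are independent of $(a_{[0,l)},Y)$. Therefore
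$$\begin{aligned}
H(a_{[0,l)}\mid Y)+nH(p)&\le H(a_{[0,l+n)}\mid Y)\\
&\le H(B_n)+H(a_{[0,l+n)}\mid Y_n)\\
&=H(B_n)+H(a_{[-n,l)}\mid Y).
\end{aligned}$$
Subtract $H(a_{[0,l)}\mid Y)$ and let $l\to\infty$. This gives
$$H(a_{[-n,0)}\mid\mathcal F,Y)\ge nH(p)-O_\delta(\log n).$$
Using (5) and letting $n\to\infty$, we get $H(a_{-1}\mid\mathcal F,Y)\ge H(p)$ for every $\delta>0$.

As $\delta\to0$, $Y\to\eta_z$ in probability. Conditional entropy of a finite-valued variable $a$ is upper semicontinuous under such convergence. This is because $H(a\mid W)$ is the infimum of $\mathbb E[-\log q(a\mid W)]$ over continuous probability kernels $q$ bounded away from zero. Hence $H(a_{-1}\mid\mathcal F,\eta_z)\ge H(p)$. Apply (5) with $U=0$. ∎

## 4. The leafwise measure determines the Poincaré function

**Proposition 5.** *If $\Gamma_z=\{0\}$ almost surely, then $j\pi_z$ is measurable with respect to $\sigma(\mathcal F,\eta_z)$, modulo null sets.*

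**Proof of Theorem D, assuming Proposition 5.** If (i) fails, then $\Gamma_z=\{0\}$ almost surely by Lemma 3. Propositions 4 and 5 give $H(a_{[-n,0)}\mid j\pi_z)\ge nH(p)$. Given $x_0$, the block $a_{[-n,0)}$ carries the same information as $(\omega_{-n},\dots,\omega_{-1},x_{-n})$. This is (ii). ∎

**Proof of Proposition 5.** Shrink $Z_1$ so that $\Gamma_z=\{0\}$ everywhere on it.

*Step 1: framed orbits.* For $\zeta=(z,v)\in Z_1\times\mathbb R^*$ put
$$P_n^\zeta(u)=P_n^z(vu),\qquad\eta^\zeta=v^{-1}\cdot\eta_z .$$
The point $\zeta$ is determined by $\omega$ and the functions $P_n^\zeta$. Define
$$\hat T\zeta=(Tz,D_1v),\qquad S_r\zeta=(z,rv)\ \ (r>0),\qquad\zeta+t=\big(z^{vt},\,v\pi_z'(vt)\big).$$
The last operation is defined when $z^{vt}\in Z_1$. The last two operations commute with $\hat T$. By (4) and Lemma 2,
$$\begin{aligned}
P_n^{\hat T\zeta}&=P_{n+1}^\zeta,&\eta^{\hat T\zeta}&=\eta^\zeta,\\
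P_n^{S_r\zeta}(u)&=P_n^\zeta(ru),&\eta^{S_r\zeta}&=r^{-1}\cdot\eta^\zeta,\\
P_n^{\zeta+t}(u)&=P_n^\zeta(t+u),\quad&\eta^{\zeta+t}&=\eta^\zeta-t .
\end{aligned}\tag{6}$$

Both $\hat T$ and $S_r$ preserve the measure $\mathbb P\times dv/|v|$. The set
$$F=\{(z,v):|v|\ge1,\ |D_nv|<1\text{ for all }n<0\}$$
is a fundamental domain for $\hat T$. It has finite measure, since $1\le|v|\le\max_i\sup|f_i'|$ on $F$. So the quotient $X=(Z_1\times\mathbb R^*)/\hat T\cong F$ carries a finite measure $m$ that is invariant under every $S_r$. Write $[\zeta]$ for the class of $\zeta$.

Let $\Phi$ be the Markov kernel on $X$ that sends $[\zeta]$ to $[\zeta+t]$, where $t$ has law $\chi\,\eta^\zeta$. We claim that $m\Phi\ll m$. Let $\hat N\subset Z_1\times\mathbb R^*$ be null. By Lemma 2(d), for almost every $z$ and $\eta_z$-almost every $s$, the orbit $z^s$ lies in $Z_1$ and the fibre of $\hat N$ over it is null. Then $(z^s,v\pi_z'(s))\notin\hat N$ for almost every $v$. Fubini's theorem proves the claim.

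Call a family $(\rho_r)$ of probability measures on $X$ *uniformly absolutely continuous* if $\sup_r\rho_r(B)\to0$ as $m(B)\to0$. This property survives applying an arbitrary scaling $S_{c(r)}$ to each $\rho_r$. It also survives applying $\Phi$, because $0\le\Phi1_B\le1$ and $\int\Phi1_B\,dm\to0$ as $m(B)\to0$.

*Step 2: two pasts with the same leafwise measure.* Let $z,\tilde z$ have law $\mathbb P$, share the values of $x_0$, $(\omega_n)_{n\ge0}$ and $\eta$, and be conditionally independent given these values. Suppose that the proposition fails. Then $j\pi_z\ne j\pi_{\tilde z}$ with positive probability.

Let $v$ be independent and uniform in $[1,2]$. Put $\zeta=(z,v)$ and $\tilde\zeta=(\tilde z,v)$. The germ $\psi=(P_0^\zeta)^{-1}\circ P_0^{\tilde\zeta}$ is tangent to the identity at $0$. So for some fixed integer $q\ge2$, the event
$$\psi(s)=s+cs^q+O(s^{q+1})\quad\text{with }c\ne0$$
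has positive probability. We condition on this event.

The laws of $[\zeta]$ and $[\tilde\zeta]$ are absolutely continuous with respect to $m$. Also $\eta^\zeta=\eta^{\tilde\zeta}$. Since the future letters agree, $P_n^{\tilde\zeta}=P_n^\zeta\circ\psi$ for all $n\ge0$, on a neighbourhood of $0$ that does not depend on $n$.

*Step 3: magnify, move, and magnify again.* For $r\in\{1,\frac12,\frac13,\dots\}$, choose $t_r$ with conditional law $\chi\,\eta^{S_r\zeta}=\chi\,\eta^{S_r\tilde\zeta}$. Put
$$\zeta_r=S_{r^{q-1}}(S_r\zeta+t_r),\qquad\tilde\zeta_r=S_{r^{q-1}}(S_r\tilde\zeta+t_r).$$
By (6),
$$\eta^{\zeta_r}=\eta^{\tilde\zeta_r},\qquad P_n^{\zeta_r}(u)=P_n^\zeta(rt_r+r^qu). \tag{7}$$
On any given compact set, for small $r$ and all $n\ge0$,
$$P_n^{\tilde\zeta_r}=P_n^{\zeta_r}\circ\psi_r,\qquad
\psi_r(u)=\frac{\psi(rt_r+r^qu)-rt_r}{r^q}=u+c\,t_r^q+o(1). \tag{8}$$
The error tends to zero in $C^1_{\rm loc}$ as $r\to0$.

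By Step 1, the laws of $[S_r\zeta]$, $[\zeta_r]$ and $[\tilde\zeta_r]$ are uniformly absolutely continuous. The leafwise measures have no atom at $0$. Hence there is $\epsilon>0$ such that $|t_r|\ge\epsilon$ with probability at least $5/6$, for every $r$.

By the theorems of Lusin and Egorov, there is a compact set $K\subset F$ such that:

- $\xi\mapsto\eta^\xi$ and each map $\xi\mapsto P_n^\xi\in C^1_{\rm loc}$ are continuous on $K$;
- for each $R$, $\sup_{\xi\in K}\sup_{|u|\le R}|(P_n^\xi)'(u)|\to0$ as $n\to-\infty$;
- for every $r$, each of $[\zeta_r]$ and $[\tilde\zeta_r]$ lies in $K$ with probability at least $5/6$.

By Fatou's lemma, with positive probability the conditions $|t_r|\ge\epsilon$, $[\zeta_r]\in K$ and $[\tilde\zeta_r]\in K$ hold together for infinitely many $r$. Fix such an outcome. Along a subsequence $r\to0$ there are integers $N_r,\tilde N_r$ with
$$c\,t_r^q\to\tau\ne0,\qquad K\ni\hat T^{N_r}\zeta_r\to\xi\in K,\qquad K\ni\hat T^{\tilde N_r}\tilde\zeta_r\to\tilde\xi\in K .$$

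*Step 4: the two limits lie on one leaf.* By the definition of $F$,
$$1\le|(P_{N_r}^{\zeta_r})'(0)|=r^q\,|(P_{N_r}^\zeta)'(rt_r)|.$$
For each $n_0$, the derivatives $(P_n^\zeta)'$ with $n\le n_0$ are uniformly bounded on $[-1,1]$. Hence $N_r\to+\infty$, and likewise $\tilde N_r\to+\infty$.

Next, (8) gives
$$1\le|(P_{\tilde N_r}^{\tilde\zeta_r})'(0)|=|\psi_r'(0)|\cdot\Big|\big(P_{\tilde N_r-N_r}^{\hat T^{N_r}\zeta_r}\big)'(\psi_r(0))\Big|.$$
By the second property of $K$, the difference $\tilde N_r-N_r$ is bounded below. The same argument with $\psi_r^{-1}$ bounds it above. We may therefore assume that it equals a constant $l$.

Passing to the limit in (8) gives $P_n^{\tilde\xi}(u)=P_{n+l}^\xi(u+\tau)$ for every $n\in\mathbb Z$. The letters of $\tilde\xi$ are those of $\xi$ shifted by $l$, because the future letters of $z$ and $\tilde z$ agree and $N_r\to\infty$. Thus $\tilde\xi=\hat T^l\xi+\tau$, and (6) gives $\eta^{\tilde\xi}=\eta^\xi-\tau$.

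On the other hand, (7) and continuity on $K$ give $\eta^{\tilde\xi}=\eta^\xi$. So $\eta^\xi$ is invariant, up to a scalar, under a nonzero translation. This contradicts the choice of $Z_1$. ∎

## 5. Critical points, and the proof of Theorem B(1)

In this section $M$ is an interval.

**Lemma 6.** *With positive probability there is $t$ such that $\pi_z'(t)\ne0$ and $\pi_z(t)$ is critical for $f_{\omega_0}$.*

*Proof.* Suppose not. For fixed $t$ we have $P_n'(t)\ne0$ for $n\ll0$. By stationarity and induction on $n$, almost surely no $P_n$ has a critical point. Then $P_n(\mathbb R)$ is an open interval in $M$ containing no critical point of $f_{\omega_n}$, so it lies in $Q_n$. Hence $\pi_z(\mathbb R)\subset\bigcap C_n$, contradicting Lemma 1. ∎

**Corollary 7.** *The number of ergodic stationary measures with $h>0$ that satisfy (i) is at most the number of points of $M$ that are critical for some $f_i$.*

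*Proof.* Let $E_\nu$ be the set of points whose random orbit almost surely equidistributes towards $\nu$. These sets are disjoint, and $\nu(E_\nu)=1$. By (i) and Lemma 6, $E_\nu$ has full Lebesgue measure in a neighbourhood of some critical point. ∎

**Proof of Theorem B(1).** By Lemma 6 and ergodicity, for almost every $z$ there are $n\ge2$ and $t$ such that $P_{-n}(t)$ is critical for $f_{\omega_{-n}}$. Then $\pi_z'(t)=0$.

Suppose that $\tilde z\in Z_1$ has the same Poincaré function, and write $\tilde P_j=P_j^{\tilde z}$. Since $\pi_{\tilde z}'(t)=0$, there is $l\ge1$ such that $\tilde P_{-l}(t)$ is critical for $f_{\tilde\omega_{-l}}$.

This gives two representations of $\pi_z(t)$ in the form $f_w(f_i(c))$. As there are no critical relations, they coincide. In particular $\tilde\omega_{-1}=\omega_{-1}$ and $\tilde P_{-1}(t)=P_{-1}(t)$.

The point $P_{-1}(t)$ is not critical for $f_{\omega_{-1}}$, since otherwise $\pi_z(t)$ would have another representation, with $w$ empty. So the identity $f_{\omega_{-1}}\circ\tilde P_{-1}=f_{\omega_{-1}}\circ P_{-1}$ gives $\tilde P_{-1}=P_{-1}$ near $t$. By analyticity this holds everywhere, and $\tilde x_{-1}=x_{-1}$.

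Thus $j\pi_z$ determines $(\omega_{-1},x_{-1})$, and (ii) fails. Apply Theorem D and Corollary 7. ∎

## 6. Polynomials: proof of Theorem A

Assume that (ii) holds. We construct an infinite compact set $K$ with $f_i^{-1}(K)=K$ for all $i$. By Theorem D and Corollary 7, this proves Theorem A. In this section critical points are complex.

A polynomial with at most one critical value has at most one critical point. If this held for every $f_w$, then for each $\omega$ there would be at most two nondegenerate cylinders of each length, and $h=0$. So we can fix a word $s$ such that
$$f:=f_s\quad\text{has at least two critical values.}$$
Let $Z_2\subset Z_1$ be the conull set of orbits whose past contains every word infinitely often.

We use the following consequence of Picard's theorem. Two nonconstant, algebraically dependent entire functions define a map from $\mathbb C$ to an irreducible affine curve. This map lifts to the normalization of the curve, which must therefore be $\mathbb C$ or $\mathbb C^*$. The normalization map is proper and generically injective. Its coordinates are polynomials in the first case and Laurent polynomials in the second.

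Call a Laurent polynomial *two-sided* if it has poles at both $0$ and $\infty$.

### Case 1: some $z\in Z_2$ has $\pi_z=L_0(e^g)$, with $g$ entire and $L_0$ two-sided

The functions $e^g$ and $P_{-n}$ are algebraically dependent. Consider the corresponding curve in $\mathbb C^*\times\mathbb C$. The first coordinate is a nonconstant unit on it. So the normalization is $\mathbb C^*$, and this coordinate is a monomial. In a suitable parameter,
$$P_{-n}=L_n(e^{g/m_n}),\qquad\mathbb C(e^g,P_{-n})=\mathbb C(e^{g/m_n}),$$
with $m_n\ge1$. The Laurent polynomial $L_n$ is two-sided because $L_0$ is.

These fields increase with $n$, so $m_n$ divides $m_N$ for $n\le N$. The degree of $L_n$ as a rational map is the degree of $e^g$ over $\mathbb C(P_{-n})$. It is non-increasing, so it equals a constant $d$ for $n\ge n_0$.

For $N>n\ge n_0$, put $F=f_{\omega_{-n-1}}\circ\dots\circ f_{\omega_{-N}}$ and $q=m_N/m_n$. Then
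$$F(L_N(y))=L_n(y^q),\qquad\deg F=q. \tag{9}$$
The map $y\mapsto(y^q,L_N(y))$ is generically injective. So for generic $u$, the numbers $L_N(y)$ with $y^q=u$ are all the $q$ roots of $F(x)=L_n(u)$. By continuity they exhaust the roots for every $u\in\mathbb C^*$.

Write $e_F(x)$ for the local degree of $F$ at $x$. We have shown that whenever $F(x)=L_n(u)$, there is $y$ with $y^q=u$ and $L_N(y)=x$. For this $y$,
$$e_{L_n}(u)=e_F(x)\,e_{L_N}(y). \tag{10}$$

Fix $n\ge n_0$ and $c\in\mathbb C$, and choose $N$ with $q>d^2$. By (10), $e_F\le d$ on $F^{-1}(c)$, so this fibre has more than $d$ points. A two-sided Laurent polynomial of degree $d$ has exactly $d$ critical points in $\mathbb C^*$, counted with multiplicity. So some $x\in F^{-1}(c)$ is not a critical value of $L_N$.

Applying (10) with this $x$ shows that $L_n$ has the same local degree $\rho_n(c)$ at all points of $L_n^{-1}(c)$. Counting critical points gives
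$$\sum_c\big(1-1/\rho_n(c)\big)=1.$$
Therefore $\rho_n=2$ on a two-point set $V_n$, and $\rho_n=1$ elsewhere. Let $\sigma_n$ be the segment joining the two points of $V_n$.

For any $N>n\ge n_0$, (9) now gives $\rho_n(F(x))=e_F(x)\rho_N(x)$ for all $x$. In particular, the critical values of $F$ lie in $V_n$. Choose affine coordinates in which $V_n$ and $V_N$ are $\{\pm1\}$. Then $F^2-1=(x^2-1)R^2$ for a polynomial $R$. The solutions $F$ of this Pell equation are the Chebyshev polynomials, up to sign. Hence $F^{-1}(\sigma_n)=\sigma_N$.

It follows that $f$ has exactly two critical values. Let $\sigma$ be the segment joining them. Then $\sigma_n=\sigma$ whenever $n\ge n_0$ and the letters just before time $-n$ spell $s$.

An occurrence of the word $ss$ in the remote past gives $f^{-1}(\sigma)=\sigma$. An occurrence of $s\,i\,s$ then gives $f_i^{-1}(\sigma)=\sigma$. So $K=\sigma$ works.

### Case 2: no $z\in Z_2$ has a Poincaré function of that form

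**Claim.** *Let $z,\tilde z\in Z_2$ with $\pi_z=\pi_{\tilde z}$. Suppose that $F=f_{\omega_{-1}}\circ\dots\circ f_{\omega_{-n}}$ and the corresponding polynomial $\tilde F$ for $\tilde z$ have the same degree. Then $\tilde P_{-n}=A\circ P_{-n}$ for a real affine map $A$.*

*Proof.* We have $F\circ P_{-n}=\tilde F\circ\tilde P_{-n}$, so $P_{-n}$ and $\tilde P_{-n}$ are algebraically dependent. Suppose that the normalization of their curve is $\mathbb C^*$. By properness, at each of its two ends one of the coordinates has a pole, and the relation then forces both to have one. This puts us in Case 1.

Hence $P_{-n}=R\circ g$ and $\tilde P_{-n}=\tilde R\circ g$, where $R,\tilde R$ are polynomials with $F\circ R=\tilde F\circ\tilde R$. They have equal degrees.

After composing with affine maps, we may assume that $R$ and $\tilde R$ are monic with zero constant term. Put $D=\deg F$. Then $R^D-\tilde R^D$ has degree at most $(D-1)\deg R$, which forces $R=\tilde R$. This gives $A$. It is real because $P_{-n}$ and $\tilde P_{-n}$ are real and nonconstant on $\mathbb R$. ∎

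At most two real affine maps satisfy $F\circ A=F$. So $\pi_z$ and $\omega_{[-n,0)}$ together leave at most two possibilities for $x_{-n}$. By (ii),
$$H(\omega_{[-n,0)}\mid\pi_z)\ge nH(p)-\log2\qquad\text{for all }n.$$
Thus the mutual information between $\pi_z$ and $(\omega_n)_{n<0}$ is at most $\log2$. Since it is finite, the conditional law of $(\omega_n)_{n<0}$ given $\pi_z$ is almost surely absolutely continuous with respect to the Bernoulli measure.

Consequently there are a function $\pi$ and a set $\Omega$ of pasts, of positive Bernoulli measure, such that each element of $\Omega$ is the past of some $z\in Z_2$ with $\pi_z=\pi$.

Fix $i$. For $0\le j\le4$ let $u_j$ be the word $s^{4-j}\,i\,s^j$, so that
$$f_{u_j}=f^j\circ f_i\circ f^{4-j}.$$
Here powers of $f$ denote iterates. The five words $su_js$ have the same length $\ell$. By the density theorem, $\Omega$ has relative measure greater than $1-(\min_l p_l)^\ell$ in some cylinder that fixes $\omega_{[-n,0)}$.

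So there are $z_0,\dots,z_4\in Z_2$ with the same Poincaré function and the same $\omega_{[-n,0)}$, such that in $z_j$ this block is immediately preceded by $su_js$. Apply the Claim to $z_0$ and $z_j$ at the four endpoints of the blocks $s$, $u_j$, $s$. We obtain real affine maps $A_0,\dots,A_3$, depending on $j$, with
$$A_0\circ f=f\circ A_1,\qquad A_1\circ f_{u_0}=f_{u_j}\circ A_2,\qquad A_2\circ f=f\circ A_3 .$$

Hence $A_1$ permutes the critical points of $f$, and $A_2$ permutes its critical values. A finite set with at least two points is preserved by at most two real affine maps. So the five polynomials $f_{u_j}=A_1\circ f_{u_0}\circ A_2^{-1}$ take at most four values.

Say $f_{u_j}=f_{u_l}$ with $j<l$. Cancelling $f^{4-l}$ on the right shows that $G=f^j\circ f_i$ commutes with $f^{l-j}$. Let $K$ be the filled Julia set of $f$. Since $G$ is proper, $x$ has a bounded orbit under $f^{l-j}$ if and only if $G(x)$ does. Thus $G^{-1}(K)=K$, and so $f_i^{-1}(K)=K$.

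This holds for every $i$, and Theorem A is proved. ∎

## 7. Zero entropy is exceptional

Let $M$ be $[0,1]$ or the circle. Let $f_i^t$, $t\in[0,1]$, be self-maps of $M$ that are $C^2$ in $(t,x)$. For an orbit starting at $x$ put $\alpha_j=\partial_tf^t_{\omega_j}(x_j)$, and define
$$V_n(\omega,x)=\sum_{j=0}^{n-1}\frac{\alpha_j}{D_{j+1}},\qquad V=\lim_{n\to\infty}V_n .$$
The limit exists almost surely if $\lambda>0$. Informally, $-V$ is the velocity at which $x$ must move with $t$ to keep its itinerary under $\omega$.

We say that $V$ is *random* for $\nu$ if $V(\omega,x)\ne V(\tilde\omega,x)$ with positive probability. Here $x$ has law $\nu$, and $x,\omega,\tilde\omega$ are independent.

**Proposition 8.** *Let $E$ be the set of $t$ for which $(f_i^t)$ has an ergodic stationary measure with $\lambda>0$, $h=0$ and $V$ random. Then $E$ has Hausdorff dimension zero.*

*Proof.* For $\gamma\in\{\frac12,\frac13,\dots\}$, let $E_\gamma$ be the set of $t$ having such a measure for which $\lambda>\gamma$, and $|V(\omega,x)-V(\tilde\omega,x)|>\gamma$ with probability greater than $\gamma$. These sets cover $E$. Fix $\gamma$ and $\epsilon>0$. It suffices to show that $\dim_HE_\gamma\le26\epsilon/\gamma$.

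*Step 1: a countable family of codes.* Let $L\ge2$ bound all first and second partial derivatives of the maps. Let $s_j$ be the largest half-open dyadic interval containing $x_j$ whose length $|s_j|$ is at most $|f'_{\omega_j}(x_j)|/(8L^2)$.

Take $t\in E_\gamma$ and a corresponding measure. Then $\log|s_0|$ is integrable, so $H(s_0)<\infty$. Since $h=0$,
$$H(s_{[0,b)}\mid\omega_{[0,b)})=o(b).$$

Let $\mathcal Q$ be the countable family of all functions
$$q(s_{[0,b)}\mid w)=\tfrac12q_0(s_{[0,b)}\mid w)+\tfrac12\prod_{j<b}|s_j|^2 .$$
Here $b\ge1$, and for each word $w$ of length $b$ the function $q_0(\cdot\mid w)$ is nonnegative, rational, finitely supported and of total mass at most one. Since $|s_j|\le1/16$, the function $q(\cdot\mid w)$ also has mass at most one.

Take $b$ large and let $q_0$ increase to the true conditional law. By dominated convergence we find $q\in\mathcal Q$ with $\mathbb E[-\log q]<\epsilon\gamma b/10$. Extend $q$ multiplicatively to lengths $n$ divisible by $b$, and put $A=e^{\epsilon n}$.

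Let $w,\tilde w$ be words of length $n$. Call $t$ *admissible* for $(w,\tilde w)$ if there is a point $x$ such that:

1. $q(s_{[0,n)}\mid w)\ge A^{-1}$ for the orbit of $x$ under $w$, and likewise for $\tilde w$;
2. along both orbits, $|D_j/D_i|\le Ae^{-\gamma(i-j)}$ for $0\le j\le i\le n$;
3. $|V_n(w,x)-V_n(\tilde w,x)|>\gamma$.

By Markov's inequality, condition 1 fails with probability at most $\gamma/5$. By Birkhoff's theorem, condition 2 holds with probability tending to one. Condition 3 holds with probability greater than $\gamma$ for large $n$.

So for each $t\in E_\gamma$ there are $q$ and $n_0$ such that, for all multiples $n\ge n_0$ of $b$,
$$t\text{ is admissible for a set of pairs }(w,\tilde w)\text{ of probability at least }\gamma/2. \tag{11}$$

*Step 2: few parameters are admissible.* Fix $q$, a large $n$, and $(w,\tilde w)$. Constants $C$ depend only on $L$ and $\gamma$.

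Classify the pairs $(t,x)$ satisfying conditions 1–3 by the following data: the two codes $s_{[0,n)}$, and the cells of a grid of mesh $A^{-8}$ that contain $t$ and the two endpoints $x_n$. By condition 1 there are at most $A$ choices for each code. So there are at most $CA^{26}$ classes.

Let $(t,x)$ and $(\hat t,\hat x)$ lie in one class. Put $\delta=\hat t-t$, and let $\Delta_j=\hat x_j-x_j$ along $w$. Taylor's formula gives
$$\Delta_{j+1}=f'_{\omega_j}(x_j)\Delta_j+\alpha_j\delta+R_j,\qquad|R_j|\le L(\Delta_j^2+\delta^2).$$
On the circle this holds in $\mathbb R$, because both sides have modulus less than $1/2$.

Since the codes agree, $L|\Delta_j|\le|f'_{\omega_j}(x_j)|/2$. Condition 2 gives $|f'_{\omega_j}(x_j)|\ge A^{-1}$. Hence
$$|\Delta_j|\le2A\big(|\Delta_{j+1}|+2L|\delta|\big). \tag{12}$$

Put $u_j=|\delta|+A^{-8}e^{-\gamma(n-j)}$. Then $u_j\le2A^{-8}$, and $e^{-\gamma(i-j)}u_i\le u_j$ for $i\ge j$. We prove by downward induction that $|\Delta_j|\le A^2u_j$.

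This holds for $j=n$. If it holds for all larger indices, then (12) gives $|\Delta_j|\le CA^3u_j$. So $|R_i|\le CA^6u_i^2\le CA^{-2}u_i$ for all $i\ge j$. Solving the recursion backwards, we obtain
$$\Big|\Delta_j+\delta\sum_{i=j}^{n-1}\frac{D_j}{D_{i+1}}\alpha_i\Big|
=\Big|\frac{D_j}{D_n}\Delta_n-\sum_{i=j}^{n-1}\frac{D_j}{D_{i+1}}R_i\Big|
\le A^{-7}e^{-\gamma(n-j)}+CnA^{-1}u_j .$$
In particular $|\Delta_j|\le CnAu_j\le A^2u_j$, which completes the induction.

At $j=0$ the last display gives, for large $n$,
$$|\hat x-x+\delta\,V_n(w,x)|\le e^{-\gamma n}+\gamma|\delta|/4 .$$
The same holds for $\tilde w$. Subtracting and using condition 3, we get $|\delta|\le4e^{-\gamma n}/\gamma$.

Thus the parameters admissible for $(w,\tilde w)$ meet at most $CA^{26}$ cells of a grid of mesh $e^{-\gamma n}$. Averaging over $(w,\tilde w)$ shows that the parameters satisfying (11) meet at most $CA^{26}$ cells as well.

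For fixed $q$ and $n_0$, the parameters satisfying (11) for all multiples $n\ge n_0$ of $b$ therefore form a set of dimension at most $26\epsilon/\gamma$. Countably many such sets cover $E_\gamma$. ∎

## 8. Typical systems

### 8.1 Proof of Theorem B(2)

By Theorem B(1), it suffices to prove two statements for almost every $\mathbf t$.

**There are no critical relations.** Apply Sard's theorem in the coordinates $t_{i,1}$. On an open set of full measure, all critical points are interior and nondegenerate. Locally on this set they are continuous functions of $\mathbf t$, smooth in any finite number of coordinates.

List the triples $(i,c,w)$ in order of non-decreasing length of $w$. Let $y_1,y_2,\dots$ be the corresponding points $f_w(f_i(c))$. We show by induction that, almost everywhere, $y_1,\dots,y_n$ are distinct and are not critical for any of the maps.

Suppose that this holds at $\mathbf t$ for $n-1$. By its definition $y_n=f_j(y)$, where $y$ is a critical point of $f_j$ or an earlier point of the list. If an earlier point is defined as $f_j(y')$, then $y'\ne y$ by the inductive hypothesis.

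Choose a polynomial $\alpha$ with $\alpha(y)=1$, with $\alpha(y')=0$ for all these $y'$, and with $\alpha'=0$ at the critical points of $f_j$. Perturb $f_j$ in the direction $\alpha$. Then $y_n$ has velocity $1$, while $y_1,\dots,y_{n-1}$ and all critical points have velocity $0$.

So each difference $y_n-y_l$ with $l<n$, and each difference $y_n-c$, has a nonzero partial derivative in some coordinate. On a coordinate line, the zeros of a function at which its derivative is nonzero form a countable set. Fubini's theorem completes the induction.

**No ergodic stationary measure has $\lambda>0$ and $h=0$.** Apply Proposition 8 along each coordinate $t_{i,s}$. The exceptional set of $\mathbf t$ is the projection of a Borel set of pairs $(\mathbf t,\nu)$, so it is measurable and Fubini's theorem applies.

We conclude that for almost every $\mathbf t$ and any such measure $\nu$, all the sums
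$$\sum_{j\ge0:\ \omega_j=i}\frac{x_j^{\,s}}{D_{j+1}}$$
are almost surely functions of $x=x_0$ alone. A finite signed measure on $[0,1]$ is determined by its moments. So the measure $\sum_{j:\omega_j=i}\delta_{x_j}/D_{j+1}$ is also a function of $x$ alone. Multiplying its mass at $x$ by $f_i'(x)$, we see that the same is true of
$$W_i=\sum_{j\ge0:\ x_j=x,\ \omega_j=i}\frac1{D_j}.$$

Suppose that $\nu$ has no atoms. For a nonempty word $w$, the map $f_w$ is analytic and is not the identity, so it has finitely many fixed points. Hence almost surely $x_j\ne x$ for all $j\ge1$. Then $W_1=1_{\{\omega_0=1\}}$, which is not a function of $x$.

Suppose instead that $x$ is an atom of $\nu$. The chain started at $x$ returns to $x$ almost surely. For every first-return word $u=u_1u_2\cdots$, the constants $W_i$ satisfy
$$W_i=1_{\{u_1=i\}}+W_i/f_u'(x).$$
Every letter begins some first-return word, so every $W_i$ is nonzero. Choosing $i\ne u_1$ gives $f_u'(x)=1$ for every first-return word $u$. Thus $D_n=1$ at all return times, which contradicts $\lambda>0$. ∎

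### 8.2 Proof of Theorem C

**Part 1.** It suffices to work in an open set $\mathcal U\subset\mathcal E$ defined by $\theta<|f_i'|<\Lambda$, for fixed $1<\theta<\Lambda$. There the construction of §2.2 applies uniformly to every orbit. Each derivative $\pi_z^{(s)}(0)$ is continuous in the tuple and in $z$.

Cover the circle by finitely many closed arcs $B$, each contained in an open arc $\hat B$ of length less than $1/\Lambda$. Every $f_i$ is injective on $\hat B$. Call two orbits $z,\tilde z$ an *$(i,B)$-pair* if $x_0=\tilde x_0$ and
$$(\omega_{-1},x_{-1})\in\{i\}\times B,\qquad(\tilde\omega_{-1},\tilde x_{-1})\notin\{i\}\times\hat B,\qquad|D_{-1}(z)|\ge|D_{-1}(\tilde z)| .$$

Let $\mathcal O_{i,B}\subset\mathcal U$ be the set of tuples for which there is $r$ such that $\pi_z$ and $\pi_{\tilde z}$ have different $r$-jets at $0$ for every $(i,B)$-pair. The conditions defining a pair are closed, and the space of sequences is compact. So $\mathcal O_{i,B}$ is open.

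To prove density, take any $r\ge3$ with $\sum_{j\ge1}(\Lambda\theta^{-r})^j\le1/8$. Let $\beta$ be a smooth function with values in $[0,1]$, equal to $1$ on $B$ and supported in $\hat B$. For large $N\in2\pi\mathbb N$, replace $f_i$ by
$$f_i(x)+N^{1/2-r}\beta(x)\cos(Nx).$$
The perturbation tends to zero in $C^{r-1}$, and $r$ can be taken arbitrarily large. So it suffices to show that the new tuple lies in $\mathcal O_{i,B}$ for large $N$.

Apply the chain rule to $g_1\circ g_2\circ\cdots$, with $g_j$ as in (2). For $s\in\{r,r+1\}$ it gives
$$\pi_z^{(s)}(0)=\sum_{j\ge1}f^{(s)}_{\omega_{-j}}(x_{-j})\frac{D_{-j}^s}{D_{-j+1}}+o(N^{s-r+1/2}), \tag{13}$$
uniformly in $z$. To justify the error term, note that the remaining terms are products of at least two derivatives of the $g_j$, of orders $s_l\ge2$ with $\sum(s_l-1)=s-1$. Their sum is $O(1)$ for $s=r$. It is $O(N^{1/2})$ for $s=r+1$, because at most one factor has order $r$.

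In (13) we have
$$f_i^{(s)}(x)=N^{s-r+1/2}\big(\beta(x)\cos^{(s)}(Nx)+o(1)\big),$$
and the derivatives of the other maps are $O(1)$. The $j$-th weight has modulus at most $|D_{-1}|^s(\Lambda\theta^{-r})^{j-1}$.

Given an $(i,B)$-pair, choose $s\in\{r,r+1\}$ with $|\cos^{(s)}(Nx_{-1})|\ge1/2$. For $\tilde z$, the term $j=1$ is $O(1)$. Therefore, for large $N$,
$$|\pi_z^{(s)}(0)-\pi_{\tilde z}^{(s)}(0)|\ge N^{s-r+1/2}\Big(\big(\tfrac12-\tfrac18-\tfrac18\big)|D_{-1}(z)|^s-o(1)\Big)>0 .$$
This proves density.

Now take a tuple in the open dense set $\bigcap_{i,B}\mathcal O_{i,B}$. Two orbits with the same $x_0$ and different $(\omega_{-1},x_{-1})$ form, in some order, an $(i,B)$-pair for some $i$ and $B$. So $j\pi_z$ determines $(\omega_{-1},x_{-1})$, and (ii) fails.

Every ergodic stationary measure with $h>0$ therefore satisfies (i). By uniform expansion, $\pi_z(\mathbb R)$ is the whole circle. So such a measure is equivalent to Lebesgue measure, and there is at most one.

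**Part 2.** Every stationary measure has $\lambda>0$. For the family $(f_1+t,f_2,\dots,f_k)$ we have $V=\sum_{j:\omega_j=1}1/D_{j+1}$.

If $\omega$ begins with the letter $1$ followed by $N$ letters $2$, then $V=1/f_1'(x)+O(\theta^{-N})$. If $\omega$ begins with $N$ letters $2$, then $V=O(\theta^{-N})$. So $V$ is random for every measure, and Proposition 8 applies.

**Part 3.** By parts 1 and 2, the tuples with a unique stationary measure are dense in $\mathcal E$. The compact set of stationary measures depends upper semicontinuously on the tuple, so these tuples form a $G_\delta$ set.

An absolutely continuous stationary measure exists for every expanding tuple [P], so the unique stationary measure is absolutely continuous. Finally, Breiman's theorem [Br] states that for a Feller chain on a compact metric space with a unique stationary measure, the empirical measures from every starting point converge to it almost surely. ∎
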